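\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Levi}{Levi}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
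\newtheorem{question}[equation]{Question}
\newtheorem*{maintheorem}{Main Theorem}
\numberwithin{equation}{section}
\begin{document}
\title[On entire curves and specialness]{On entire curves and specialness for complex projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the existence of good minimal models implies Campana's conjecture that every special projective manifold contains a dense entire curve, and that any two of its points lie on an entire curve. In fact Runge's theorem holds for maps from $\C$ to such a manifold. The main step is an unconditional Runge theorem for sections of families of singular Calabi--Yau varieties which avoid the singularities.
\end{abstract}
\maketitle

\section{Introduction}

\begin{definition}
A holomorphic map $g$, defined near a compact set $K\subset\C$, is {\em approximable} by a class of maps if, for every finite $\Sigma\subset K$ and every $k$, it is a uniform limit near $K$ of maps in the class having the same $k$-jets as $g$ on $\Sigma$. A complex manifold $X$ has the {\em Runge property} if, whenever $\C\setminus K$ is connected, every such map to $X$ is approximable by entire curves $\C\to X$.
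\end{definition}

Campana and Winkelmann \cite{CW} proved that a projective manifold satisfying the $h$-principle is special in the sense of \cite{C}, and asked about the converse. That converse has been disproved by Wu and Zhou \cite{WZ}, using sources of large dimension. The conjecture behind the question concerns the source $\C$. It predicts that a special manifold contains a dense entire curve, and that any two of its points lie on an entire curve (\cite{C}, \cite[\S2]{CW}, see also \cite{I}). It is known for rationally connected manifolds (\cite{CW2}, \cite{DGX2}, \cite{ADGWX}), and for surfaces by \cite{BL} and \cite{O1}.

We derive it in all dimensions from the standard conjecture of the minimal model program:

\smallskip
\noindent $(GM_n)$ \ Every projective klt pair $(Y,\Delta)$ of dimension at most $n$, with $\Delta$ rational and $K_Y+\Delta$ pseudo-effective, has a good minimal model.

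\begin{maintheorem}
Assume $(GM_n)$, and let $X$ be a special projective manifold of dimension $n$. Then:
\begin{enumerate}
\item $X$ has the Runge property.
\item Every countable subset of $X$ lies on an entire curve. In particular $X$ is $\C$-connected and contains a dense entire curve.
\end{enumerate}
\end{maintheorem}

The analytic content is the following unconditional theorem. From now on $D\subset\C$ is a closed disc, and $K$ is a finite union of disjoint closed Jordan discs in its interior. A {\em family} is a projective morphism to a smooth algebraic curve $T$ which contains $D$, the coordinate of $D$ being rational on $T$. It is {\em Calabi--Yau} if its general fibre is irreducible and normal, with canonical singularities and trivial canonical bundle.

\begin{theorem}\label{cy}
Let $\cZ\to T$ be a Calabi--Yau family and $S\subset\cZ$ a closed algebraic subset. Assume that, over $D\setminus K^\circ$, the set $S$ has codimension at least two in each fibre, and $\cZ\setminus S\to T$ is smooth and surjective. Let $g$ be a section near $K$ which maps no component of $K$ into $S$. Then $g$ is approximable by sections over $D$ which avoid $S$ over $D\setminus K^\circ$.
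\end{theorem}

\begin{remark}
\begin{enumerate}
\item $(GM_3)$ is a theorem \cite{KMM}. In top dimension the hypothesis is only applied to $X$ itself. So the Main Theorem is unconditional for $n\le3$, and for fourfolds which are uniruled or have $\kappa>0$ \cite{L}. An argument for projective abundance has been announced in \cite{O3}; we do not use it.
\item The second variation along frames which are unitary on the boundary of a disc is due to Du, Guo and Xie \cite{DGX} and to \cite{O2}; see \cite{I}. It does not control a disc on a given compact set, which is the point of Runge's theorem. We show that, without an abelian factor, interpolation at $P$ points can be kept up on a disc larger by a factor $e^s$ with area $O(sP^2)$ (\S\S\ref{Sdisc}--\ref{Sgrow}). We then show that area small compared to $P^2$ turns interpolation at general points into approximation (\S\ref{Sapp}).
\end{enumerate}
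\end{remark}

\section{`Specialness'}

\subsection{Orbifold bases}

A {\em quotient} of $X$ is a normal projective variety $Y$ with a dominant map $X\dasharrow Y$ whose general fibre is irreducible. For a prime divisor $E\subset Y$, let $m(E)$ be the least multiplicity, in the pull-back of $E$ to a smooth model of $X$ mapping to $Y$, of a component dominating $E$. It depends only on the valuation defined by $E$. Put $\Delta_Y=\sum(1-1/m(E))E$.

\begin{proposition}\label{tower}
Assume $(GM_n)$. If $X$ is special, every quotient of positive dimension has a model $Y$ with a fibration $Y\to Y'$, $\dim Y'<\dim Y$, whose general fibre $(F,\Delta_Y|_F)$ is klt, with $-(K_F+\Delta_Y|_F)$ ample or torsion.
\end{proposition}

\begin{proof}
By \cite[\S2]{C}, $K_Y+\Delta_Y$ is not big on some smooth model. The same then holds on a log resolution. If it is not pseudo-effective, take a Mori fibre space \cite{BCHM}. Otherwise take a good minimal model and its Iitaka fibration. No divisor is extracted, so the boundary is still $\Delta_Y$.
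\end{proof}

\subsection{Lifting curves}

A map defined near $K$ is called {\em general} if no component of $K$ is sent into a certain proper algebraic subset. This subset depends only on the varieties and maps under discussion.

\begin{lemma}\label{newton}
Let $\pi:V\to V'$ be a dominant morphism of projective varieties, and $g:K\to V$ a general map. If $\pi g$ is approximable by a class of maps, then $g$ is approximable by lifts of these maps, defined near $K$. Moreover $g$ is approximable by Nash maps. A germ which agrees with a germ of $\pi g$ to sufficiently high order lifts to $V$.
\end{lemma}

\begin{proof}
This is Tougeron's form of Newton's method. Take a transcendence basis $x'$ for $V'$, complete it by $x''$ to one for $V$, and let $t$ be a primitive element, with equation $Q(x',x'',t)=0$. Along $g$ these functions are meromorphic, and we clear denominators by a polynomial. Let $g'_\nu\to\pi g$, with high order contact on a suitable finite set. Then $Q(x'g'_\nu,x''g,tg)$ is divisible by a high power of $\partial_tQ$, and the quotient tends to $0$. Newton's method gives roots $t_\nu\to tg$ with high order contact, and these define the lifts. The same argument applies to germs. For Nash maps, let $V'$ be a point and approximate $x''g$ by rational functions.
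\end{proof}

A curve in a quotient $Y$ is {\em liftable} if all its germs lift to a smooth model of $X$ mapping to $Y$. By Lemma \ref{newton}, close approximations of a general liftable curve on $K$ are liftable on $K$, provided they have high order contact with it on a suitable finite set.

\begin{lemma}\label{div}
There is an open $Y^\circ\subset Y$, with complement of codimension at least two, on which $Y$ and the support of $\Delta_Y$ are smooth, and such that a general curve in $Y^\circ$ is liftable if its contact orders with each $E$ are divisible by $m(E)$.
\end{lemma}

\begin{proof}
Over a general point of $E$ there is a point at which the map from the model of $X$ reads $(x_1^{m(E)},x_2,\dots,x_{\dim Y})$.
\end{proof}

\section{A Fermat trick}

Both types of fibre in Proposition \ref{tower} are dominated by Calabi--Yau varieties.

\begin{proposition}\label{fermat}
Let $(\cY,\Delta)\to T$ be a family with general fibre $(F,\Delta_F)$ as in Proposition \ref{tower}. Let $\cY^\circ$ be open, with complement of codimension at least two in $F$, and with $F$ and the support of $\Delta_F$ smooth on it. Let $g$ be a section near $K$ meeting $\cY^\circ\setminus\Delta$ on each component. Then there are a Calabi--Yau family $\cZ$, a map $\cZ\dasharrow\cY$ over $T$, and $S\subset\cZ$ of codimension at least two in the general fibre, such that:
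\begin{enumerate}
\item $g$ lifts to $\cZ$, with no component mapped into $S$.
\item Away from finitely many points of $T$, the set $\cZ\setminus S$ maps to $\cY^\circ$, and each component $E$ of $\Delta$ pulls back to $m(E)$ times a Cartier divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $K_F+\Delta_F$ has order $r$. Let $\sigma$ trivialise its $r$-th multiple over $\C(T)$. Multiply $\sigma$ by a rational function so that its orders along $g$ are divisible by $r$. Let $\cZ$ be the variety of $r$-th roots of $\sigma$. This is the index one cover, which has the required properties.

Suppose $M=-(K_F+\Delta_F)$ is ample, and put $R=\bigoplus_l H^0(F,\lfloor lM\rfloor)$. The cone $\operatorname{Spec}R$ is klt \cite{Ko}. Its canonical module is $\bigoplus_l H^0(\lfloor K_F+\Delta_F+lM\rfloor)=R(-1)$ by \cite{W}. Off the vertex it is a Seifert bundle over $F$, with multiplicity $m(E)$ over $E$. For $k\ge 3$ sufficiently divisible and $\sigma\in R_k$ general, put
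\[
Z=\{\sigma+x_1^k+\dots+x_{k-1}^k=0\}\subset\operatorname{Proj}R[x_1,\dots,x_{k-1}].
\]
By Bertini $Z$ is klt, and by adjunction $K_Z\sim0$. So $Z$ is canonical. This construction can be made over $\C(T)$. Let $S$ consist of $\Sing Z$, the locus $x=0$, the locus over the vertex, and the preimage of $F\setminus\cY^\circ$. Each has codimension at least two, and (2) holds. For (1), lift $g$ meromorphically to the cone and clear denominators. Take $x_1$ a large constant and $x_3=\dots=x_{k-1}=0$, and solve for $x_2$.
\end{proof}

\section{Metrics on a Calabi--Yau family}\label{Smet}

A Calabi--Yau variety is {\em strict} if no finite cover which is \'etale over its smooth locus has positive irregularity. In \S\S\ref{Smet}--\ref{Sapp}, $\cY$ is a normal Calabi--Yau family with strict general fibres, and $n>0$ is their dimension. We fix radii $0<r_0<\dots<r_6<1<r_7$, and any holomorphic coordinate $w$ on $T$ defined near $\{|w|\le r_7\}$. The finitely many bad fibres in this disc are assumed to lie in $\{|w|<r_0\}$. We put $\A=\{r_0\le|w|\le r_7\}$, and write $\D_r$ for the disc of radius $r$. Our goal is:

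\begin{proposition}\label{step}
There is $s>0$ such that every section $g$ of $\cY_{reg}$ near $\overline\D_{e^{-s}}$ is a uniform limit on $\overline\D_{r_0}$ of sections of $\cY_{reg}$ near $\overline\D_{e^{s/2}}$.
\end{proposition}

\subsection{Potentials}

Embed $\cY$ in $\P^m\times T$. Let $\tilde\cY$ be a resolution which is the blow-up of an ideal with zero set $\Sing\cY$. Over $\A$ it is a simultaneous log resolution. Let $j$ be a row of homogeneous generators of this ideal, of large degree $d$. Let $\cC$ be the punctured cone over $\cY_{reg}$, with points $(p,w)$, $p\in\C^{m+1}$. Put
\[
y=\log|p|^2,\qquad \ell=d^{-1}\log|j|^2-y,\qquad \omega_j=\omega_{FS}+\ddb\ell .
\]
We may assume that $\ell\le0$ and that $\omega_j+\ddb|w|^2$ is K\"ahler on $\tilde\cY$. We identify $(1,1)$-forms with Hermitian forms, and take $n$-th powers along the fibres.

Let $\Omega$ be a rational relative $n$-form generating the relative canonical sheaf over $\A$. Each fibre $Y_w$, $w\in\A$, carries a Ricci-flat metric $\omega=\omega_{FS}+\ddb\varphi_w$, with $\omega^n=e^{c(w)}|\Omega|^2$ and $c$ continuous \cite{EGZ}. The estimates are uniform in $w$ (see \cite{DGG}). Thus the normalised $\varphi_w$ are uniformly bounded, and depend continuously on $w$ in $C^\infty_{loc}$ on the smooth locus.

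\begin{lemma}\label{sing}
Over $\A$, for small $\beta>0$:
\begin{enumerate}
\item $\omega_1=\omega_{FS}+\ddb e^{\beta\ell}$ is semipositive, and $J=(\omega_1^n/\omega^n)^{1/n}\ge ce^{c|\ell|}$ for some $c>0$.
\item $\omega_{FS}^n/\omega^n\to0$ at $\Sing\cY$.
\item For every $\varepsilon>0$, each regular point close enough to $\Sing\cY$ has a vertical vector $v\ne0$ with $\partial\ell(v)=0$ and $\omega_{FS}(v)\le\varepsilon\omega_j(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\omega_1\ge\beta e^{\beta\ell}(\omega_j+\beta|\partial\ell|^2)$. On $\tilde\cY$ the form $\Omega$ is holomorphic, and the fibrewise norm of $\partial\ell$ grows like a fixed power of $e^{-\ell}$.

(2) Otherwise a general linear projection of $Y_w$ would be \'etale in codimension one near a singular point. This contradicts purity of the branch locus.

(3) Work near a point of the exceptional divisor $\{t_1\cdots t_k=0\}$ of $\pi:\tilde Y_w\to Y_w$. Each of its components has a nonzero tangent vector in $\ker d\pi$. If this kernel has dimension at least two, choose $v$ in a constant extension of it. Otherwise its generator $v_0$ is tangent to all components. Then $\partial\ell(v_0)$ is bounded, and we correct $v_0$ by $O(t_1)\partial/\partial t_1$.
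\end{proof}

Put $C_1=2\sup|\varphi|+3$. For small $\delta$, let $\tilde\varphi$ be smooth in all variables and so close to $\varphi$ on $\{\delta\ell\ge-3C_1\}$ that its fibre metric there is $(1+O(\delta))\omega$. Using a regularised maximum, put
\[
\varphi_0^+=\min\big((1+\delta)\tilde\varphi-\delta\ell,\ C_1\big),\qquad
\varphi_0^-=\max\big((1-\delta)\tilde\varphi+\delta\ell,\ e^{\beta\ell}-C_1\big).
\]
The first branches are used only on a compact subset of $\cY_{reg}$, and the second only where $\delta\ell\le-1$. Add to both functions a large multiple of $|w|^2-r_1^2$, and glue the second to $0$ by a maximum. We get bounded continuous functions $\varphi^\pm$, with $\varphi^-$ defined over the whole disc and
\[
g_0:=\omega_{FS}+\ddb\varphi^-\ge0 .
\]
For $|w|\ge r_2$, Lemma \ref{sing} gives the following. We have $g_0^n\ge(1-C\delta)\omega^n$, and $g_0=\omega_1$ on the fibres near $\Sing\cY$. For each branch of $\varphi^+$, where it is used, $\omega_{FS}+\ddb\varphi^+$ is bounded by a positive form of fibre volume at most $(1+C\delta)\omega^n$. For this form $\partial/\partial w$ has lifts of norm at most $C_\delta$.

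\subsection{Flat directions}

For a function $\psi$ on the vertical tangent bundle of $\cY_{reg}|_\A$, let $L\psi$ be the trace of its Levi form over the Levi-Civita horizontal lifts of an $\omega$-unitary basis. Let $Z$ be the set of vertical vectors $v\ne0$ with $\Rm(v,\bar v)=0$, where $\Rm$ is the curvature of $\omega$. Strictness is used only in the next lemma.

\begin{lemma}\label{hol}
For every compact $Z_0\subset Z$ and every $\varepsilon>0$ there is a smooth $\psi$, compactly supported off the zero section, with $L\psi\le1$ on $Z$ and $L\psi\le1-1/\varepsilon$ on $Z_0$.
\end{lemma}

\begin{proof}
Otherwise Hahn--Banach, on the one point compactification of $Z$, gives a finite positive measure $\nu\ne0$ on $Z$ killing every $L\psi$. By disintegration we may assume that it lives over one fibre $Y$.

Since $\omega$ is Ricci-flat, $L$ commutes with multiplication by functions of $|v|$, and acts on polynomials in $v,\bar v$ as the connection Laplacian. After a cut-off in $|v|$, the moment $M=\int v\otimes v\otimes\bar v\otimes\bar v\,d\nu$ is therefore a nonzero harmonic tensor on $Y_{reg}$. It is smooth and semipositive.

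The function $\ell-\varphi$ tends to $-\infty$ at $\Sing Y$ and has Laplacian at least $-n$. So its Dirichlet integral on $\{\ell-\varphi>-t\}$ is $O(t)$, and $Y_{reg}$ is parabolic. Hence $\tr M$ is constant. Then the bounded subharmonic function $|M|^2$ is constant, and $M$ is parallel.

The integral of $|\Rm(hv,\overline{hv})|^2$ is a contraction of $hM$. It thus vanishes for every $h$ in the holonomy group. By \cite[Theorem B and \S7]{GGK}, the restricted holonomy group of a strict $Y$ is a product of standard groups $SU$ and $Sp$, with no trivial summand. Each is transitive on the unit sphere of its summand. So the curvature of one summand vanishes on a set of positive measure, and then identically. This is absurd.
\end{proof}

\section{Extremal discs}\label{Sdisc}

We choose constants in the order $R$, $1/\alpha$, $1/\delta$, $A$, $1/s$, each large in terms of the previous ones. None depends on $g$. Finally $N\to\infty$, and we put
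\[
\rho=R/N,\qquad P=\lfloor\delta N\rfloor,\qquad \Lambda=\exp(12sA^2N).
\]
Constants in $\lesssim$ depend only on the family. Constants $C_\delta$ may depend on $R,\alpha,\delta$, and constants $C_g$ on $g$. Let $G$ be a lift to $\cC$ of a section close to $g$, and let $w_j$ be $O(P)$ distinct points of $\overline\D_{r_4}\setminus0$. They will be chosen in \S\ref{Sapp}.

The {\em depth} of $z\in\D$ is $N\log(1/|z|)$, and the {\em ring} is the set of depths $[1,8]$. We write $\oint$ for the mean on $\partial\D$, $\|\cdot\|$ for the $L^2$ norm there, $\cP_z$ for the Poisson integral, and $\av$ for averages. We cover the depths $[2,7]$, with bounded overlap, by $N$ {\em boxes} $Q$ of size about $1/N$ and centre $z_Q$. Each lies in a slightly larger box $Q'$ in the ring.

\subsection{The functional}

A {\em nice disc} is a smooth map $F=(p,w):\overline\D\to\cC$, holomorphic inside, such that $F(0)=G(0)$, the function $w/z$ has no zeros, and $r_6<|w|<r_7$ on $\partial\D$. Fix a smooth subharmonic $\varpi\ge0$ on this last annulus, which vanishes near $|w|=1$ and is $-\log$ of a defining function near the edges. Put
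\[
\Gamma=|\ell|+\sqrt{1+y^2}+\varpi .
\]
A bounded disc is {\em admissible} if $\Gamma$ is bounded on its boundary values, and it is a limit in $H^2$ of nice discs along which $\Gamma$ converges in $L^1(\partial\D)$.

We use further variables $\tau\in[-2s,s]$, $\lambda\in(0,\Lambda^{-5/4}]$ and $z_j\in\overline\D_{r_6}$. Put
\begin{gather*}
u=\frac{\tau-\log|w/z|}{\rho},\qquad \chi(y)=\Lambda\sqrt{\Lambda^2+y^2}-\Lambda^2,\\
\Phi^\pm=y+\varphi^\pm+\lambda(\chi(y)+\Lambda y)+e^u .
\end{gather*}
The three summands $y+\varphi^-$, $\lambda(\chi+\Lambda y)$, $e^u$ of $\Phi^-$ are subharmonic along $F$. Let $\mu_0,\mu_1,\mu_2$ be the radial probability measures which are uniform on the depths $[1,8]$, $[3,4]$, $[4,5]$. Put
\begin{gather*}
I=\int\Phi^-d(\mu_1-\mu_2),\qquad E=\oint\Phi^+-\int\Phi^-d\mu_0-\tfrac92I,\\
\cG=1+\oint\big(\delta\lambda\chi(y)+\Lambda^{-2}|\ell|+\Lambda\varpi\big).
\end{gather*}
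The mean depth of $\mu_0$ is $9/2$, so $E$ does not see the area at depth greater than $8$. Fix $\vartheta$ with $\vartheta(0)=0$, $0<\vartheta'<1/100$ and $\vartheta''<0$. We shall almost minimise $\cF-A^2N\tau$, where
\begin{multline*}
\cF=\tfrac92I+E+A^2\vartheta(E/A^2)+\oint(\alpha e^u+e^{-u})+\sqrt\cG\\
+\log(\Lambda^{-5/4}/\lambda)+e^{\Lambda^2}\sum_j|F(z_j)-G(w_j)|^2 .
\end{multline*}
The infimum is the same over nice and over admissible discs.

At a given disc, the linearisation of the first three terms is $(1+\vartheta')(\oint\Phi^+-\int\Phi^-d\mu)$. Here $\mu$ is a radial probability measure comparable to $\mu_0$. We write
\[
\cD v=\oint v-\int v\,d\mu .
\]
For $v$ subharmonic near $\overline\D$, this is the integral of the Riesz measure against a radial decreasing weight. By the Schwarz lemma it decreases when $v$ is composed with a univalent self-map of $\D$ fixing $0$.

The disc $G(e^{-s}z)$, with $\tau=-s$, has $\cF\le C_\delta$. Also $\cF\ge-C_\delta$ always. So almost minimisers satisfy
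\begin{equation}\label{apriori}
\cF\le3sA^2N,\qquad \tau>-2s,\qquad \lambda\ge\Lambda^{-3/2},\qquad \cD y\lesssim sA^2N .
\end{equation}
It follows that $\oint|y|\le\Lambda$, and that $\oint\varpi$ and $\Lambda^{-2}\int\chi\,d\mu$ are exponentially small in $N$. Since $\chi''=(1+\chi/\Lambda^2)^{-3}$, the factor $\chi''(y)$ below will be harmless. Moreover $\|u\|=O(\log N)$. Hence $\cP_z|w-w(z)|\to0$ uniformly on the ring, and $|z_j|<r_5$.

\subsection{Variations}

Let $\zeta_0,\zeta$ be the outer functions with boundary moduli
\[
|\zeta_0|^2=\frac{e^u}{4\rho^2},\qquad |\zeta|^2=|\zeta_0|^2+\frac{\alpha e^u+e^{-u}}{4\rho^2(1+\vartheta')} .
\]
The Levi form of $\Phi^-$ is $g_1+|\zeta_0|^2|dw/w|^2$, where $g_1=g_0+\lambda\,\ddb(\chi+\Lambda y)$.

In \S\ref{Sflat} we shall add to $\cF$ a small term $\Psi$. It is continuous, bounded below, depends only on $F$ on the ring, and is smooth when $F$ maps the ring to $\cC$. We allow for it here.

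\begin{proposition}\label{ext}
There is an admissible $F$, with $\tau,\lambda,z_j$, within $\Lambda^{-3}$ of the infimum and with the following properties. We call it {\em extremal}.
\begin{enumerate}
\item The common inner factor $\theta$ of the entries of $j(F)$ has $|\theta(0)|\ge1-N^{-10}$. In particular $F(z)\in\cC$ at depth at least $1/2$.
\item There is a positive form $q=q_1+|\zeta|^2|dw/w|^2$ on $F^*T\cC$ over $\partial\D$, with $q_1>0$. Up to a factor whose logarithm has mean $o(1/N)$, its volume on $\ker dw$ is at most $(1+C\delta)\lambda\,\omega^n\wedge|\partial y|^2$, and its total volume is at most this times $|\zeta|^2|dw/w|^2$.
\item Let $\cM$ be the $L^2(q)$-closure of the module of variations defined below. Let $V\in\cM$ satisfy $V(0)=0$ and $V(z_j)\in\C F'(z_j)$. Move the $z_j$ so that $F(z_j)$ is fixed to first order. Then
\[
\cQ(V):=\oint q(V)-\int\big(g_1(V)+|\zeta_0\,dw(V)/w|^2\big)d\mu\ \ge\ -\frac{\Levi\Psi(V)}{1+\vartheta'} .
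\]
If $\Psi=0$, then $|\partial\cF(V)|\le1+(\oint q(V))^{1/2}$ when the $z_j$ move with bounded speed, and
\[
A^{-2}|\vartheta''|\,|\partial E(V)|^2+\cG^{-1/2}|\partial\sqrt\cG(V)|^2\lesssim\cQ(V).
\]
If moreover $\tau<s$, then $|\partial\cF/\partial\tau-A^2N|\le1$.
\end{enumerate}
In (3), $\cG$ includes two small terms which are added in the proof.
\end{proposition}

\begin{proof}
Let $T_k$ be multiplication by the row $j(F)$ on polynomials modulo $z^k$. Following Szeg\H{o}, consider
\[
B_k(F)=\oint\log|j(F)|^2-\tfrac1k\log\det T_kT_k^* .
\]
The log-determinant is plurisubharmonic in $F$. Write $j(F)$ as the product of $\theta$, an outer function, and a row $\tilde j$ of unit boundary norm. Multiplication by $\tilde j$ is a contraction, so $B_k\ge-\log|\theta(0)|^2$. For a nice disc, $T_{\tilde j}T_{\tilde j}^*$ is invertible and differs from the identity by a trace class operator. So $B_k\to0$ for nice discs.

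Fix a nice disc within $\Lambda^{-4}$ of the infimum, and then large $M$ and $k$. Let $b$ be convex, zero on $[0,1/2]$, and equal to $-\log(1-t)$ near $t=1$. Add $\Lambda^{-2}B_k/2d+\oint b(\Gamma/M)$ to $\cG$. The admissible discs with $\Gamma\le M$ form a closed subset of $H^2$. By the Borwein--Preiss principle \cite{BP}, the functional attains its minimum there after adding an arbitrarily small multiple of an average of squared distances. At this minimum the added terms are at most $O(N\Lambda^{-3})$. This gives (1).

Take finitely many polynomial vector fields $\xi_i$ in $p$, with coefficients holomorphic in $w$, which are tangent to the cone, vanish where $j=0$, and span $T\cC$. Let $a_i$ be bounded holomorphic functions with $|a_i|=O((M-\Gamma)^3)$ on $\partial\D$. The sections $V=\sum a_i\xi_i(F)$ form our module of variations. If $a_i(0)=0$, composing the flows of the $\xi_i$ for the times $ta_i(z)$ gives discs $F^t$, holomorphic in small $t$, with velocity $V$.

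These discs are admissible. Indeed, apply the same flows to nice approximants $F_\nu$, after smoothing the $a_i$ and multiplying them by outer functions. Take these of modulus $1$ where $\Gamma(F_\nu)\le M+1$ and of modulus $e^{-C\Gamma(F_\nu)}$ where $\Gamma(F_\nu)\ge M+2$. They tend to $1$, the flows are defined, and $\Gamma$ changes by a bounded amount.

Replace $\varphi^+$ at each boundary point by its active branch. This gives a smooth majorant of the functional along $F^t$ with a minimum at $t=0$. Its derivative vanishes and its Laplacian is nonnegative. We obtain (3), with $q$ replaced by the Levi form $q_0$ of all the boundary terms.

Take the $a_i$ to be $z^l$ times trigonometric polynomials times a fixed outer function, and let $l\to\infty$. The interior terms disappear, so $q_0\ge0$ almost everywhere. On the other hand, $q_0$ contains a negative multiple of $\omega_j$ which is bounded away from $0$ independently of $M$. Near $\Sing\cY$, lift the vector of Lemma \ref{sing}(3) so that $\partial y=0$. On it the Levi form of $b(\Gamma/M)$ is nonpositive, and $q_0$ is negative. So the boundary values avoid a neighbourhood of $\Sing\cY$ which does not depend on $M$.

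Now bound each term of $q_0$ by a semipositive form, using \S\ref{Smet} for $\varphi^+$. The terms containing $\omega_{FS}$ with exponentially small coefficients are absorbed. The horizontal terms $C_\delta|dw|^2$ are negligible, since $|\zeta|\gtrsim N/R$. The term $\Lambda\varpi$ changes the logarithm of the volume by $O(N+\varpi)$ on a set of exponentially small measure. The barrier changes it by $O_N(\log M+b)$ on a set of measure $O_N(1/M)$. This gives (2). Finally (3) extends to $\cM$ by continuity.
\end{proof}

\subsection{Frames}

Multiplication by $z$ is a pure isometry of $\cM$. By the Wold decomposition, $\cM=W\cdot H^2(\C^{n+2})$, where $W$ is a holomorphic frame which is $q$-unitary on $\partial\D$. In the same way the vector fields with $dw=0$ give a frame $W^v$ with $n+1$ members. Put
\[
\sigma=\zeta z\,dw(W)/w,\qquad H=W^*g_1W+\sigma^*\sigma,\qquad H^v=W^{v*}g_1W^v .
\]
The row $\sigma$ is holomorphic, with $|\sigma|\le1$. For a positive matrix $H$ put $\cE(H)=\tr(H-1)-\log\det H\ge0$. Put $\gamma(z)=\cP_z\log(1+e^{-2u})$. Let $B$ be the Blaschke product with zeros $0$ and the $z_j$. On the ring $|B|\ge1-C\delta$.

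\begin{lemma}\label{frames}
On the ring, $\det H$ and $\det H^v$ are at least $(1-C\delta)\chi''(y)g_0^n/\omega^n$. For $k\in H^2$,
\begin{multline}\label{vert}
\int|k|^2\Big(\cE(H^v)+\log^+\frac{g_0^n}{\omega^n}\Big)d\mu\\
\le C\cD|k|^2+C\delta\|k\|^2+C'\sum_i\Levi\Psi(BkW_i^v),
\end{multline}
where $C'\asymp1$. If $\Psi=0$, the averages of $\tr H$ on the boxes are bounded, those of $|\ell|$ are at most $C_\delta$, and for $h\in H^2(\C^{n+2})$,
\begin{equation}\label{tot}
\cQ(BWh)+\int|h|^2\cE(H)\,d\mu\lesssim\cD|h|^2+\alpha\|h\|^2+\int|h|^2\min(\gamma,1)\,d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta$ be the $\C^*$-invariant volume form on $\cC$ defined by $\Omega\wedge dw$, made holomorphic by a polynomial in $w$. The functions $\Theta(\xi_{i_1},\dots,\xi_{i_{n+2}})$ have no common zero in $\cC$ over $\A$. By the Nullstellensatz, $(\theta\theta_1)^C/\Theta(W)$ lies in the Smirnov class, where $\theta_1$ is the inner factor of a polynomial in $w$ without zeros on $\A$. Both $|\theta|$ and $|\theta_1|$ tend to $1$ on the ring. Hence $\log|\Theta(W)|\ge\cP_z\log|\Theta(W)|-o(1)$ there. Proposition \ref{ext}(2) and the continuity of $c(w)$ give the bound for $\det H$. The same argument applies to $H^v$.

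Summing Proposition \ref{ext}(3) over the sections $BkW^v_i$ gives \eqref{vert}. For the $BkW_i$, the two interior forms have traces differing by at most $1-|\zeta_0/\zeta|^2\le\alpha+\min(\gamma,1)$. So $\sum_i\cQ(BkW_i)+\int|k|^2\cE(H)d\mu$ is bounded as in \eqref{tot}. Since $\cQ\ge0$ on $B\cM$, Cauchy--Schwarz gives \eqref{tot}. Taking for $k$ the Szeg\H{o} kernel at $z_Q$ bounds $\av_{Q'}\tr H$. The bound for $|\ell|$ follows from Lemma \ref{sing}(1).
\end{proof}

We shall also use the peak functions
\begin{equation}\label{peak}
k=\frac{2}{\log L}\sum_{N/L\le l\le N/\sqrt L}\frac{(z\bar z_Q/|z_Q|)^l}{l}.
\end{equation}
As $L\to\infty$ they tend to $1$ on $Q'$, with $N\cD|k|^2\lesssim1/\log L$ and $N\|k\|^2\lesssim L$.

\subsection{Comparison with smaller discs}

\begin{lemma}\label{comp}
Let $F$ be extremal, with $\Psi=0$.
\begin{enumerate}
\item $\cG\le C_\delta$ and $\int(g_1-g_0)(F')\,d\mu\le C_\delta N^2$.
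\item $\int(g_0(F')+\rho^2|\zeta_0'|^2)\,d\mu\lesssim A^2N^2$. Both $E$ and the contribution of $e^u$ to $E$ are $O(A^2)$.
\item $\oint e^{-u}\le C_\delta$, and $m_k:=\oint(u+k)_-\le C_\delta e^{-k^2/5}+N^{-9}$ for $0\le k\le\sqrt N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compare with discs $F\circ\iota$, where $\iota$ is univalent, $\iota(0)=0$, and $\D_{r_6}\subset\iota(\D)\Subset\D$. After a generic small dilation they are admissible. By concavity we may use the linearised functional. The last term of $\cF$ is unchanged. Since $y+\ell$ is subharmonic, the new value of $\oint|\ell|$ is at most $\Lambda+C_g$. Since $\chi+\Lambda y$ is subharmonic, $\lambda\oint\chi$ increases by at most $C_A\lambda\Lambda N^2$. Both effects are exponentially small.

Compare with $F(rz)$ and $\tau+\log r$. This replaces $u$ by $u(rz)$. For $\log r=-N^{-2}$ the term $\varpi$ disappears, and we may halve $\lambda$ at the same time. Nothing else increases by more than $C_\delta$. This proves (1). For $\log r=-20/N$ we find that $\cD\Phi^-$ drops by $O(A^2)$. This drop dominates $\int\log(1/|z|)\Delta\Phi^-$ over the depths at most $10$, and (2) follows.

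For (3) we may replace $F$ by $F(rz)$ and let $r\to1$ at the end. Let $\iota$ uniformise the component of $\{|w|<e^{\tau+\rho k}\}$ containing $0$. Let $\omega_k$ be the harmonic measure of the new part of its boundary. There $u\le-k$, so $\omega_k\le m_{k-1}$. The new function $\tilde u$ satisfies $\tilde u\ge u\circ\iota$, with equality on the old boundary, and $\tilde u=-k$ on the new one. So all the terms other than $\oint e^{-u}$ increase by at most $C_\delta\omega_k+N^{-10}$ in total. By Jensen's inequality from the new boundary, $\oint e^{-u}$ drops by at least
\[
\oint_{\{u<-k\}}\big(e^{-u}-e^k+e^k(u+k)\big)\gtrsim e^km_{k+1}.
\]
The case $k=0$ bounds $\oint e^{-u}$. In general $e^km_{k+1}\le C_\delta m_{k-1}+CN^{-10}$, and (3) follows.
\end{proof}

\section{Extremal discs and flat curves}\label{Sflat}

\begin{proposition}\label{flat}
For every $\varepsilon>0$ there is $t_0$ such that, for $\delta$ small in terms of $\varepsilon$ and $N$ large, every extremal disc with $\Psi=0$ satisfies, on every box,
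\[
\av_Q\,g_0(F')^{1/2}\le\varepsilon\big(\av_{Q'}\,g_0(F')\big)^{1/2}+t_0N .
\]
\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples $F_0$ with $\delta\to0$, with $N\to\infty$ as fast as we like, and with $t=N^{-2}\av_{Q'}g_0(F_0')\to\infty$.

{\em Step 1: a perturbation.} Put $h=\kappa_0/(N\sqrt t)$, where $\kappa_0$ is a small constant chosen last. For a disc $F$, with projection $f$ to $\cY$, let $\nu$ be the convolution of $g_0(F')/(N^2t)$ with a probability kernel on $\D_h$ which is the square of a smooth function. Let $t(F)$ be an average of $N^{-2}g_0(F')$ with a smooth weight supported in $Q'$ and positive near $\overline Q$. By Chebyshev's inequality there are $\beta_0>0$ and $b_0\in C_c^\infty(0,\infty)$, $0\le b_0\le1$, depending only on $\varepsilon$, such that $\av_Qb_0(\nu)\ge2\beta_0$ for $F_0$.

Choose $\varepsilon'\ll\beta_0$. Take $\psi$ from Lemma \ref{hol} for $\varepsilon'$ and
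\[
Z_0=\{v\in Z:\ J\le1/\varepsilon',\ |v|^2\in\operatorname{supp}b_0\}.
\]
Near the diagonal of $\cY_{reg}^2$ choose a smooth vertical vector $v(x,x')$ at $x$ which equals $x'-x$ to first order along the fibres. Let $d(x,x')\ge0$ be smooth, comparable to the squared distance near the diagonal, and a positive constant away from it. With a cut-off function $b_1$ equal to $1$ near $0$ and of small support, put
\[
\psi^\sharp(z)=\psi\Big(\frac{v(f(z),f(z+h))}{\kappa_0}\Big)\,b_1\Big(\int_0^1d(f(z),f(z+rh))\,dr\Big).
\]
Now put $L=\delta^{-1/2}$, $\kappa=(\log L)^{-1/2}$, and $\Psi=\kappa\Psi_0/N$, where
\[
\Psi_0=-\av_Qb_0(\nu)+\kappa_1\Big(\av_Q\big(\psi^\sharp+\varphi_0^--e^{\beta\ell}\big)+t(F)/t\Big).
\]
Let $F$ be extremal for $\cF+\Psi$. Then $\Psi_0(F)\le\Psi_0(F_0)+o(1)$. If $\kappa_1$ is small in terms of $\psi$ and $\beta_0$, this gives
\begin{equation}\label{lock}
\av_Qb_0(\nu)\ge\beta_0,\qquad t(F)\lesssim t/\kappa_1 .
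\end{equation}

{\em Step 2: the limit curves.} The first and second variations of $\nu$ are convolutions of $g_0(V,F')$ and of $g_0(V)$ with the first and second derivatives of the kernel. In particular $|\partial\nu(V)|^2$ is at most a constant times $\nu$ times an average of $g_0(V)$. Therefore
\[
\Levi\Psi_0(V)\le C\av_{Q'}g_0(V)-\kappa_1\av_Q\omega_1(V)
\]
for vertical $V$, where $C$ is constant along the sequence.

Apply \eqref{vert} with the function \eqref{peak}. After multiplication by $N$, its first two error terms are $o(\kappa)$. Hence $H^v\to1$ in mean on $Q'$. Moreover, if $U_i$ denotes the projection of $BkW_i^v$ to $\cY$,
\begin{equation}\label{lim}
\liminf\sum_i\Levi\Psi_0(U_i)\ge0 .
\end{equation}
Thus $\av_Q\sum\omega_1(U_i)$ is bounded. Also $g_0^n\le2\omega^n$ off a negligible part of $Q$. So $J(f)$ is bounded in probability on $Q$.

Choose $z\in Q$ at random, and consider the maps $r\mapsto f(z+hr)$, $r\in\C$. By \eqref{lock}, the expected $g_0$-area of $\D_r$ is $O(\kappa_0^2r^2/\kappa_1)$. The Fubini--Study areas are also bounded in expectation, because $\varphi_0^-$ is uniformly bounded. By Gromov compactness, a subsequence converges in law, off a discrete set, to a random entire curve $f_\infty$ in a fibre. It is not contained in the singular locus.

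Off a discrete set, the $U_i$ converge to holomorphic sections of $f_\infty^*TY_w$ with $\sum U_i\otimes\bar U_i=\omega^{-1}$. This bundle is thus a metric quotient of a trivial bundle, and has semipositive curvature. The trace of its curvature vanishes. So it is flat, and the $U_i$ are parallel. The functions $\omega(f_\infty',U_i)$ are holomorphic. By the area bound they are entire, and constant. So $f_\infty$ is a geodesic, and $v=f_\infty'(0)/\kappa_0$ is zero or lies in $Z$.

{\em Step 3: the contradiction.} We pass to the limit in \eqref{lim}, using the uniform integrability of $\tr H^v$. The term $t(F)/t$ contributes nothing, as $t\to\infty$. Neither does $b_0(\nu)$: in the limit $\sum\omega(U_i)$ and $\omega(U_i,f_\infty')$ are constant, and derivatives of the kernel have integral zero. The term $\varphi_0^--e^{\beta\ell}$ contributes at most $n-nJ$.

The term $\psi^\sharp$ vanishes near a geodesic of speed at least some fixed $c>0$, because of $b_1$. For smaller speeds it vanishes unless the speed is $O(\kappa_0)$, and then $b_1=1$. In the holomorphic coordinates $(x,(x'-x)/\kappa_0)$, parallel vectors become horizontal lifts as $\kappa_0\to0$. So for small $\kappa_0$ its contribution is at most $L\psi(v)+1$. We obtain
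\[
n\,\mathbb E(J)+\operatorname{Prob}(v\in Z_0)/\varepsilon'\le n+2 .
\]

In particular $J>1/\varepsilon'$ with probability $O(\varepsilon')$. If $J\le1/\varepsilon'$ and $\D_2$ has small area, the monotonicity formula excludes bubbles and singular points on $\overline\D_1$, so that $\nu\to|v|^2$. The area condition fails with probability tending to $0$ with $\kappa_0$. Hence $\limsup\av_Qb_0(\nu)=O(\varepsilon')$, which contradicts \eqref{lock}.
\end{proof}

\section{Growth of extremal discs}\label{Sgrow}

\begin{proposition}\label{grow}
An extremal disc with $\Psi=0$ has $\tau=s$.
\end{proposition}

\begin{proof}
Assume $\tau<s$. We shall find a variation which pushes $w$ outwards at almost no cost. By Proposition \ref{ext}(3) and Lemma \ref{comp}(3),
\begin{equation}\label{tau}
(1+\vartheta')\cD e^u+\alpha\oint e^u=A^2R+O(C_\delta).
\end{equation}
Put $\Xi=AN/\sqrt R$. Then \eqref{tau} gives
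\begin{equation}\label{zeta}
\cD|\zeta|^2+\alpha\|\zeta\|^2\lesssim\Xi^2 .
\end{equation}
Put $\phi=\zeta\,(zw'/w-1)=-2\rho z\zeta\zeta_0'/\zeta_0$. In this proof $o(1)$ refers to $A\to\infty$.

{\em Step 1: most of $\zeta$ and $\phi$ lives where $\gamma$ is small.} For a box $Q$ put $l=\log\cP_{z_Q}(e^u+e^{-u})$ and $D_Q=l-u(z_Q)\in[0,2l]$. The mean of $e^l$ over the boxes is at most $C_\delta A^2$. We have $\cP_{z_Q}|u-l|\le D_Q+2$. By the inequalities of Jensen and Harnack, on $Q'$,
\[
\rho^2|\zeta|^2\lesssim e^l\min(1,e^{-cD_Q+C\gamma}),\qquad |\phi|\lesssim R(1+D_Q)|\zeta| .
\]
Put $k=l^{2/3}$. Splitting $\partial\D$ according to whether $u<k$ gives
\[
\gamma(z_Q)\lesssim\cP_{z_Q}(u+k)_-+l^{-1/3}(1+D_Q).
\]
Call $Q$ {\em plain} if $l\ge\log A$, $\cP_{z_Q}(u+k)_-\le1/l$ and $D_Q\le(\log A)^{1/6}$. On plain boxes $\gamma=o(1)$. The other boxes contribute $o(A^2N^2)$ to
\[
N^{-1}\sum_Q\sup_{Q'}\big((1+\gamma)^2|\zeta|^2+|\phi|^2\big).
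\]
This is clear if $l<\log A$. If the second condition fails, it follows from Lemma \ref{comp}(3), as $k^2=l^{4/3}$ and $l=O(\log N)$. If only the third fails, it follows from the factor $e^{-cD_Q}$.

Since $|(\log(\zeta/\zeta_0))'|\lesssim N\gamma$, we conclude with Lemma \ref{comp}(2) and \eqref{tot} that
\begin{equation}\label{phi}
\int|\phi|^2d\mu\lesssim A^2N^2,\qquad
\int\big(|\phi+2\rho z\zeta'|^2+|\zeta|^2\cE(H)\big)d\mu\lesssim\Xi^2 .
\end{equation}

The number $\sigma H^{-1}\sigma^*$ is the squared dual norm of $\zeta z\,dw/w$. It tends to $1$ in measure on each box as $N\to\infty$, because $|\zeta|\gtrsim N/R$ and $\av_Q|\ell|\le C_\delta$. On a plain box, \eqref{tot} and \eqref{peak} show that $\av_Q\cE(H)$ is as small as we like, if $\alpha$ is small. So $|\sigma|$ is close to $1$ somewhere on the box. By the Schwarz--Pick lemma, $\sigma$ is almost constant on a hyperbolic neighbourhood of it as large as we like.

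{\em Step 2: the velocity of $F$ in the frame.} On $\partial\D$ write $\sigma^*\zeta=h^++h^-$, where $h^+\in H^2$ and $h^-$ has negative frequencies. Extend both harmonically. Co-analytic Toeplitz operators commute with the backward shift, so $\cD|h^+|^2\le\cD|\zeta|^2$. Moreover
\begin{equation}\label{var}
|h^++h^--\sigma^*\zeta|^2(z)\le\cP_z|\zeta|^2-|\zeta(z)|^2,
\end{equation}
and the right side has $\mu$-integral $\cD|\zeta|^2$.

Let $a=W^{-1}F'$, which is holomorphic at depth at least $1$. By the definition of $H$,
\[
a=H^{-1}\sigma^*(\zeta+\phi)+H^{-1}W^*g_1F' .
\]
The last term is at most $|H^{-1}|^{1/2}g_1(F')^{1/2}$. By Lemma \ref{frames}, $H^{-1}$ is bounded in $L^p$ on each box for a small $p>0$. The function $a-h^+-h^--\sigma(z_Q)^*\phi$ is harmonic. So its supremum on a smaller box is controlled by its $L^{p'}$ mean, for any $p'>0$.

We apply H\"older's inequality and sum the squares over the boxes. Here $(\av_Q|H-1|)^2\lesssim\av_Q\cE(H)$. We use Step 1, \eqref{var}, Lemma \ref{comp}, and Proposition \ref{flat} with $\varepsilon=1/R$. The result is that
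\begin{equation}\label{a}
a-h^+-h^-=\sigma^*\phi+O(\Xi)
\end{equation}
in $L^2$ of each circle of depth between $5/2$ and $6$.

By \eqref{zeta} and \eqref{phi}, the frequencies of $\phi$ below $2N/R^2$ have norm $O(\Xi)$ on these circles. So do those above $RN$. Let $\Pi$ be a smooth frequency cut-off which equals $1$ between these two values and vanishes below $N/R^2$. Its kernel lives at scales between $1/(RN)$ and $R^2/N$. By Step 1, $\sigma$ is almost constant at these scales near the plain boxes, so $\sigma^*\Pi\phi=\Pi(\sigma^*\phi)+O(\Xi)$.

Comparing frequencies in \eqref{a}, we get $h^-=O(\Xi)$. Also $a-h^+$ is, up to $O(\Xi)$, a holomorphic function of norm $O(AN)$ which vanishes to order $N/R^2$ at $0$. Put
\[
h_1(z)=\frac1{2\pi i}\int_{|t|=r}(a-h^+)(t)\Big(1-\frac{B(z)}{B(t)}\Big)\frac{dt}{t-z}.
\]
This function agrees with $a-h^+$ at the $z_j$. Estimate it on the circle of depth $3$ for the first part of $a-h^+$, and on $|t|=r_6$ for the second. As $\delta\ll R^{-2}$, we get $\|h_1\|\lesssim\Xi$.

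{\em Step 3: the variation.} Put $h=h^++h_1$ and $V=zWh$. Then $V(z_j)=z_jF'(z_j)$, and $dw(V)/w=\sigma h/\zeta$. By \eqref{tot} and Steps 1 and 2,
\[
\cQ(V)\le\cQ(BWh)\lesssim\Xi^2 .
\]
We have the identity
\[
g_1(Wh)+|\sigma h-\zeta|^2=|H^{1/2}(h-H^{-1}\sigma^*\zeta)|^2+|\zeta|^2(1-\sigma H^{-1}\sigma^*).
\]
We use it where $|H-1|\le1/2$. Elsewhere we bound the left side by $C\cE(H)(|h|^2+|\zeta|^2)$. With \eqref{phi}, \eqref{var} and $h^-=O(\Xi)$, this gives
\begin{equation}\label{small}
\int\big(g_1(V)+|\sigma h-\zeta|^2\big)d(\mu_1+\mu_2)\lesssim\Xi^2 .
\end{equation}
Hence $\|h^+\|\ge\|\zeta\|-O(\Xi)$, and $\|\sigma h^+-\zeta\|^2\le\|\zeta\|^2-\|h^+\|^2\lesssim\alpha^{-1/2}\Xi^2$.

We now compute $\partial\cF(V)$ up to $O(A\Xi)$. By Proposition \ref{ext}(3) and Lemma \ref{comp}, the terms $E$, $\sqrt\cG$ and $\oint e^{-u}$ are within this error.

The variation of $I$ is the $(\mu_1-\mu_2)$-integral of $\partial\Phi^-(V)$. Such an integral is bounded by $C/N$ times the mean of the $\bar\partial$ of the integrand. For the part of $\Phi^-$ other than $e^u$, this $\bar\partial$ is $g_1(V,F')$, which gives $O(A\Xi)$ by \eqref{small}. The variation of $e^u$ is
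\[
-\frac{e^u}{2\rho}-2\rho|\zeta_0|^2\Big(\frac{\sigma h}{\zeta}-1\Big).
\]
The $\bar\partial$ of the second term is at most $2\rho|\zeta_0'||\sigma h-\zeta|$, which again gives $O(A\Xi)$. Its contribution to $\alpha\oint e^u$ is $O(\rho\alpha^{1/4}\Xi^2)$, which is smaller. The first term is computed by \eqref{tau} and Lemma \ref{comp}(2). Altogether
\[
\partial\cF(V)=-\tfrac12A^2N+O(A^2N/\sqrt R).
\]
But Proposition \ref{ext}(3) gives $|\partial\cF(V)|\le C_\delta AN$. This is a contradiction.
\end{proof}

\section{Interpolation implies approximation}\label{Sapp}

\subsection{Fast discs of small area}

The next lemma is a quantitative form of non-uniruledness, in the spirit of Yomdin's version of Sard's theorem. We use a K\"ahler metric on $\tilde\cY$, and the holomorphic top form $\Theta=\Omega\wedge dw$.

\begin{lemma}\label{sard}
There is $C$ with the following property. Let $U\subset\cY_{reg}|_\A$ be compact, and $a,L\ge1$. Consider the $x\in U$ for which there is a disc $f:\D\to\tilde\cY$, with projection of diameter at most $1/C$ and area at most $a$, such that $\operatorname{dist}(f(0),x)\le e^{-L}$ and $|f'(0)|\ge e^L$. They form a set of measure at most $C_Ue^{Ca-2L}$.
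\end{lemma}

\begin{proof}
We work over a small disc with an algebraic coordinate $w$, and embed $\tilde\cY$ in $\P^M\times\C$. We rescale $f$ to $\D_{100}$. Logarithmic potentials give a lift $F$ to $\C^{M+1}\times\C$ whose first component is at most $1$ on $\D_{50}$, and at least $e^{-Ca}$ at some $z_1\in\D$. From a fixed finite list choose equations $\mathsf E$ of the cone, as many as its codimension, and a Jacobian minor $\mathsf J$ with $|\mathsf J(F(z_1))|\ge e^{-Ca}$. Then $\mathsf J(F)=\mathsf Q\mathsf U$, where $\mathsf Q$ is monic of degree $O(a)$ with roots in $\D_4$, and $|\log|\mathsf U||\lesssim a$ on $\D_{7/2}$.

Divide $F$ by $z^3\mathsf Q^3$, and truncate the quotient at degree $C'a$ with $C'$ large. We obtain polynomials of degree $O(a)$ with
\[
\mathsf E(\tilde F)=z^3\mathsf Q^3H_1,\qquad \mathsf J(\tilde F)=\mathsf QU_1,\qquad U_1U_2=1+H_2 .
\]
On $\D_3$ the $H_i$ are at most $e^{-C''a}$, with $C''$ as large as we like, and the others are at most $e^{Ca}$. Regard all the coefficients as unknowns. Add as unknowns the affine coordinates $x'$ of $f(0)$, the number $e^L/f_i'(0)$ for a suitable coordinate $f_i$, and a free vector $v\in\C^{n+1}$. We have $O(a)$ equations of bounded degree in $O(a)$ unknowns. They define a variety $\mathcal V$ of degree at most $e^{Ca}$.

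Measure each polynomial in $H^2(\D_3)$, in units of its bound above. Measure $x'$ in a small unit depending on $U$, from a point near which $\Theta\ne0$. The points of $\mathcal V$ given by actual discs then lie in a ball of fixed radius $r$, and the same bounds hold, up to constants, on the ball of radius $r+2$.

On that ball, Newton's method in the coordinates of the minor gives $F^*=\tilde F+z^3\mathsf Q^2H_3$ on $\D_2$, with $\mathsf E(F^*)=0$ over $\mathcal V$. It is holomorphic in the parameters and bounded by $e^{Ca}$. Keep only the local components of $\mathcal V$ which contain points given by actual discs. On them $F^*$ defines a disc $f^*$ in $\tilde\cY$, as one sees at $z_1$.

Let $V_1,\dots,V_n$ be the variations of $f^*$ along unit tangent vectors at a general point of $\mathcal V$ in the ball of radius $r+1$. By Cartan's lemma, $|\mathsf J(F^*)|\ge e^{-Ca}$ on some circle of radius between $1$ and $3/2$. There $f^{*\prime}$ and the $V_i$ are at most $e^{Ca}$. By the maximum principle
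\[
|\Theta(f^{*\prime},V_1,\dots,V_n)(0)|\le e^{Ca}.
\]
Since $|f^{*\prime}(0)|\gtrsim e^L$, the map $x'+e^{-L}v$ from $\mathcal V$ to a chart $\C^{n+1}$ has complex Jacobian at most $C_Ue^{Ca-L}$.

Apply the coarea formula on the ball of radius $r+1$, to the components of each dimension $k$. Their volume is at most $e^{Ca}\pi^k/k!$. By Lelong's inequality, almost every fibre over our set has volume at least $\pi^{k-n-1}/(k-n-1)!$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{step}}

As points $w_j$ we take $P$ equally spaced points on $|w|=r_4$, and a square grid of mesh $P^{-1/2}$ in $\{r_0<|w|<r_2\}$. Embed $g$ in a family of sections whose evaluation maps are submersive. Move its parameter, and each grid point, at random by at most $1/P$. Put $L(a)=C(a+\log P)$, with $C$ large. By Lemma \ref{sard}, we can arrange that at no grid point does the new section lie in the exceptional set for $(a,L(a))$, for any integer $a\ge1$. Let $G$ lift this section.

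Let $F$ be extremal. By Proposition \ref{grow} and \eqref{apriori}, $|w|\ge e^{s-o(1)}$ on the circle of depth $1$. Since $w$ has a single zero, it has an inverse near $\overline\D_{e^{s/2}}$. So $F$ defines a section of $\cY_{reg}$ there, with a lift $p(w)$. We show that $p-G\to0$ on $\overline\D_{r_0}$.

Regard $y$ and $\ell$ as functions of $w$. On $\D_{r_6}$ we have $y\lesssim\Lambda$, and hence $|p(w_j)-G(w_j)|\le e^{-\Lambda^2/3}$. By \eqref{apriori} and Lemma \ref{frames}, the Riesz masses of $y$ and $y+\ell$ on $\D_{r_6}$ are $O(M_0)$, where $M_0=sA^2N^2$. By the choice of $s$, the ratio $M_0/P^2$ is as small as we like.

Let $a_j$ be $1$ plus the area in $\tilde\cY$ of the section over the disc of radius $4P^{-1/2}$ about a grid point $w_j$. Let $y_j$ be the mean of $y$ on the disc of radius $P^{-1/2}$. By the choice of $G$, the derivative of the section is at most $e^{CL(a_j)}$ within distance $e^{-2CL(a_j)}$ of $w_j$. Jensen's formula gives
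\begin{equation}\label{dip}
y_j\lesssim a_j(a_j+\log P).
\end{equation}

We first show that $y\lesssim M_0$ on $\D_{r_2}$. On $\D_{r_6}$ write $y=h-y_0$, with $h$ harmonic and $y_0\ge0$ a Green potential. Then $|h|\lesssim\Lambda$ on $\D_{r_5}$, and $h\ge-C_g$ at the $P$ points of the circle $|w|=r_4$. On $\D_{r_3}$, the Poisson integral from that circle differs from its Riemann sum by $O(\Lambda e^{-cP})$, which tends to $0$ for small $s$. So $h\ge-C_g$ on $\D_{r_3}$. By averaging and \eqref{dip}, $h(w_j)\lesssim M_0$ at some grid point. Harnack's inequality gives the claim.

Next suppose $y\le M$ on $\D_r$, where $M\ge\sqrt P$, $r_1\le r-\eta<r\le r_2$ and $\eta\ge P^{-1/4}$. By Jensen's formula at $0$, on $\D_{r-\eta/4}$ we have $\sum(a_j-1)\lesssim M/\eta$ and $\int|\nabla y|\lesssim M/\eta^2$. On $|w|=r-\eta$ we bound $y$ by the mean of $y^+$ on a disc of radius $\eta/2$. We apply Poincar\'e's inequality on the grid cells, then \eqref{dip} and $\min(M,a_j^2)\le a_j\sqrt M$. This gives
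\[
\sup_{\D_{r-\eta}}y\le C\eta^{-4}M\big(\sqrt M/P+P^{-1/3}\big).
\]
Use this repeatedly, with $\eta=c/k^2$ at the $k$-th step. As $M_0/P^2$ is small, $M$ is halved each time. After $O(\log P)$ steps we get $y\le2\sqrt P$ on $\D_{r_1}$.

Finally $p-G$ vanishes, up to a negligible interpolation polynomial, at $cP$ points of a fixed compact subset of $\D_{r_1}$. Dividing by their Blaschke product gives $|p-G|\le e^{C\sqrt P-c'P}$ on $\overline\D_{r_0}$. \qed

\section{Specialness implies the Runge property}

\begin{proof}[Proof of Theorem \ref{cy}]
We argue by induction on the fibre dimension. We may assume that $\cZ$ is normal. We may add to $K$ small discs about finitely many points, with sections avoiding $S$. Thus any finite set of bad fibres may be put inside $K$. It suffices to find sections in the smooth locus outside $K$. A generic small deformation by vertical flows, fixing the jets, then avoids $S$ there.

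After blowing up points of $g$ repeatedly, $g$ lies in the smooth locus, and uniform approximation preserves the required jets. We join the components of $K$ by arcs and apply Mergelyan's theorem for sections \cite[\S3.8]{F}. So we may assume that $K$ is a Jordan disc. Over $D\setminus K$ the smooth locus is a topological fibre bundle \cite{V}. Hence $g$ extends to a smooth section $\tilde g$ over $D$.

{\em Strict fibres.} Take an increasing continuous family of Jordan domains $D_t$ with analytic boundary, from a small neighbourhood of $K$ to a neighbourhood of $D$. Let $t_*$ be the supremum of the $t$ for which $g$ is a limit on $K$ of sections of $\cZ_{reg}$ near $\overline D_t$. Apply Proposition \ref{step}, with the Riemann map of $D_{t_*}$ as coordinate. It shows that $g$ is a limit of sections on a fixed neighbourhood of $\overline D_{t_*}$. So $t_*$ is the last parameter.

{\em Abelian fibres.} Take vertical vector fields $\xi_i$ on $\cZ$ which are a basis of the translations on the fibres outside $K$. Write $\bar\partial\tilde g=\sum v_i\xi_i$. The $v_i$ vanish near $K$. By the classical theorem of Runge we solve $\bar\partial u_i=v_i$ with $u_i$ small on $K$. Then $\exp(-\sum u_i\xi_i)\tilde g$ is the required section.

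{\em Irregular fibres.} The Albanese map of a general fibre is an \'etale fibre bundle with Calabi--Yau fibres \cite[\S8]{K}. We approximate the image of $g$ in the relative Albanese torsor, by Nash sections. We then use Lemma \ref{newton} and the induction hypothesis over these sections.

{\em The general case.} If the fibres are not strict, there is a Galois cover $\cZ''\to\cZ$, \'etale over the smooth locus of the general fibre, whose fibres have irregular components. Put its bad fibres inside $K$. Its pull-back by $\tilde g$ is a torsor under the Galois group, over $D$ minus a finite set. By Riemann's existence theorem this torsor is algebraic. Twist $\cZ''$ by it. Then $\tilde g$ lifts to one component of the twist. Over its Stein factorisation, this component is a Calabi--Yau family with irregular fibres. The previous case applies to it and to the preimage of $S$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
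We prove the following by induction on the dimension of a quotient $Y$: {\em every general liftable curve $\gamma:K\to Y$ is approximable by liftable curves defined on $D$.} By Lemma \ref{newton} this statement is birationally invariant. So we may take $\pi:Y\to Y'$ as in Proposition \ref{tower}.

By induction and Lemma \ref{newton}, we may assume that $\pi\gamma$ extends to a liftable Nash curve $\gamma'$ on $D$. We pull back $(Y,\Delta_Y)$ and $Y^\circ$ by $\gamma'$ and keep the main component. We get a family as in Proposition \ref{fermat}, with the section $\gamma$ over $K$.

Since $\gamma'$ is liftable, this family has general liftable local sections at every point of $D$. We add such sections to $K$ at the bad points, and then apply Proposition \ref{fermat}. In the ample case $\cZ$ does not depend on the section, so we can add its bad points too. In the torsion case we choose $\sigma$ without zeros or poles over $D\setminus K$, so there are no new bad points.

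Theorem \ref{cy} now gives sections of $\cZ$ over $D$. Their images approximate $\gamma$, with the required jets. These images are liftable on $K$ by Lemma \ref{newton}, and outside $K$ by Lemma \ref{div}. This completes the induction.

For $Y=X$ every curve is liftable, and every curve is approximable by general ones. Exhausting $\C$ by discs gives (1). For (2), add to $K$ at each step a small disc on which the map is constant and equal to the next point of the given set, and keep that value fixed afterwards.
\end{proof}

\section{``$\C$-connected'' $\implies$ special ?}

Granting $(GM_n)$, the Main Theorem and \cite{CW} give, for projective manifolds,
\[
\text{$h$-principle}\Rightarrow\text{special}\Rightarrow\text{Runge property}\Rightarrow\text{$\C$-connected}.
\]
The first implication cannot be reversed \cite{WZ}. That $\C$-connected manifolds are special is the other half of Campana's conjecture. It is a statement of Green--Griffiths type, which we do not address. The examples of \cite{WZ} are not minimal, which leaves the following question.

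\begin{question}
Does a special projective manifold with nef canonical bundle have tangent directions, at a general point, along which it is covered by holomorphic families of entire curves? In particular, does every Calabi--Yau manifold satisfy the $h$-principle?
\end{question}

\end{document}
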